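# On the zeros of partition functions with hard constraints

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $B_1,\dots,B_m$ be events in a product of probability spaces. Suppose that each event has probability at most $p$ and depends on at most $r\ge2$ coordinates, and that each coordinate is involved in at most $c$ events. Attach to each event a complex weight of modulus at most 1. We prove that the resulting partition function is non-zero provided $p\le(10^5c^2r\ln r)^{-1}$, and that this bound is optimal up to a factor of $O(\ln r)$. Consequently, the probability that no event occurs can be approximated efficiently. The counting version of the Lovász Local Lemma previously required $p=O(c^{-2}r^{-2})$. For large $c$ the logarithm disappears, and $r$ can be replaced by the expected number of coordinates one has to inspect to rule out an event. In particular, for $k\ge 60$ one can approximately count the solutions of a $k$-CNF formula in which each variable occurs at most $2^{k/2}/450$ times. This matches the NP-hardness threshold up to an absolute constant.

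## 1. Introduction and the main results

We study partition functions in which an interaction may forbid a configuration outright. For soft interactions, Barvinok [Ba24] proved that $\mathbf E\,e^{\lambda(\phi_1+\dots+\phi_m)}\ne0$ when $|\lambda|\le(3c\sqrt{r-1})^{-1}$. Here the $\phi_i$ are 1-Lipschitz functions of at most $r$ coordinates each, and each coordinate enters at most $c$ of them. This gains a factor of $\sqrt r$ over the cluster expansion. We show that essentially the same gain is available for hard constraints, with the square root of the probability of a violation in the role of $|\lambda|$.

Let $X=X_1\times\dots\times X_n$ be a product of probability spaces. A *system of constraints with parameters* $p$, $r\ge2$, $c\ge1$ consists of events $B_1,\dots,B_m\subset X$ and sets $J_1,\dots,J_m\subset\{1,\dots,n\}$ such that

1. $\mathbf P(B_i)\le p$ for all $i$;
2. the event $B_i$ depends only on the coordinates in $J_i$, and $|J_i|\le r$;
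3. every $j$ lies in at most $c$ of the sets $J_i$.

*Weights* are measurable functions $\psi_i:X\to\mathbb C$ such that $\psi_i$ depends only on the coordinates in $J_i$ and equals 1 outside $B_i$. The partition function is
$$Z=\mathbf E\,\psi_1\cdots\psi_m .$$
We write $[B]$ for the indicator of $B$. For $\psi_i=1-[B_i]$, the number $Z$ is the probability that no constraint is violated.

**(1.1) Theorem.** *Suppose that*
$$p\le\frac1{10^5\,c^2\,r\ln r}\qquad\text{and}\qquad|\psi_i|\le1+\frac1{100\,c\ln r}\quad\text{for all } i.$$
*Then $Z\ne0$. Moreover, $(1-36p')^m\le|Z|\le(1+36p')^m$, where $p'$ is the above upper bound for $p$.*

For many constraints the factor $r$ can be removed. A *pinning* $\sigma$ is a set $U\subset\{1,\dots,n\}$ together with values $x_j\in X_j$ for $j\in U$. Let $p_i(\sigma)$ be the probability of $B_i$ when these values are fixed and the other coordinates are random. For $K$ disjoint from $U$, we denote by $(\sigma,x_K)$ the extended pinning and by $\mathbf E_K$ the expectation over $x_K$. When $K=\{j\}$, we write $(\sigma,x_j)$ and $\mathbf E_j$.

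Put $s_i(\sigma)=0$ if $p_i(\sigma)=0$ or $J_i\subset U$, and otherwise
$$s_i(\sigma)=1+\max_{j\in J_i\setminus U}\mathbf E_j\,s_i(\sigma,x_j).$$
This is the expected number of coordinates inspected, in the worst order, until $B_i$ is ruled out or no coordinate is left. We say that the system has *inspection cost* $s\ge1$ if $s_i(\sigma)\le s$ for all $i$ and $\sigma$. One can always take $s=r$. For clauses in uniform Boolean variables one can take $s=2$, since each inspection satisfies the clause with probability $1/2$.

**(1.2) Theorem.** *Suppose that the system has inspection cost $s$, that $c\ge r^3$, and that*
$$p\le\frac1{10^5\,c^2s}\qquad\text{and}\qquad|\psi_i|\le1+\frac1{100\,c}\quad\text{for all } i.$$
*Then $Z\ne0$.*

We prove Theorems 1.1 and 1.2 in Section 2. In Section 4 we show that $Z$ can vanish when $p=O(c^{-2}r^{-1})$. Thus for general constraints Theorem 1.2 has the right order, and Theorem 1.1 is off by at most $O(\ln r)$.

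The logarithm can also be removed when $c=2$. Below, $\|\cdot\|$ is the $L^2$ norm.

**(1.3) Theorem.** *Let $\psi_1,\dots,\psi_m:X\to\mathbb C$ be bounded measurable functions, where $\psi_i$ depends only on the coordinates in a set $J_i$ with $|J_i|\le r$, $r\geq 2$. Suppose that every $j$ lies in at most two sets $J_i$, and that*
$$\mathbf E\,\psi_i=1\qquad\text{and}\qquad\|\psi_i-\mathbf E_j\psi_i\|\le\frac1{6\sqrt r}\quad\text{for all } i,j .$$
*Then $\mathbf E\,\psi_1\cdots\psi_m\ne0$.*

We prove Theorem 1.3 in Section 3. The algorithmic consequences are proved in Section 5. An approximation within *relative error* $\epsilon$ means one whose logarithm is within $\epsilon$ of the true logarithm.

**(1.4) Theorem.** *Suppose that each $X_j$ has at most $q$ elements, and let $0<\epsilon<1$.*

1. *Assume that the parameters of the system are as in Theorem 1.1 or 1.2, or that $c=2$ and $p\le1/(400r)$. For fixed $q,r,c$, a deterministic algorithm approximates the probability that no $B_i$ occurs within relative error $\epsilon$ in time $(nm/\epsilon)^{O(1)}$.*
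2. *Assume that the parameters are as in Theorem 1.1 or 1.2, and that an oracle for $p_i(\sigma)$ is given. A randomized algorithm achieves the same accuracy with probability at least $3/4$. Its expected running time is polynomial in $n,m,q,1/\epsilon$, with an exponent independent of all parameters.*

**(1.5) Corollary.** *Let $k\ge60$. Consider CNF formulas in which each clause has between $k$ and $2k$ distinct variables and each variable occurs in at most*
$$d\le2^{k/2}/450$$
*clauses. The number of satisfying assignments admits a fully polynomial randomized approximation scheme, with $k$ and $d$ part of the input. For each fixed $k$ it admits a deterministic one.*

We make no attempt to optimize the constants.

**(1.6) Statistical physics: hard multi-spin interactions.** Let $\nu(x)$ be the number of constraints violated by a configuration $x$, and let $u=e^{-\beta}$, where $\beta$ is the inverse temperature. Theorems 1.1 and 1.2 show that $\mathbf E\,u^{\nu}$ has no zeros in a disc $|u|\le\rho$ with $\rho>1$ independent of $n$ and $m$. This disc contains all temperatures, including zero. The theorem of [Ba24] covers $|\beta|=O(1/(c\sqrt r))$, with no assumption on $p$. The later paper [Ba26] enlarges that range in the presence of an external field, again for soft interactions.

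**(1.7) Computer science: the counting local lemma.** Each event shares coordinates with at most $D=r(c-1)$ others. The local lemma of Erdős and Lovász [EL75] gives a solution when $ep(D+1)\le1$. The problem of counting the solutions under a condition of this type was taken up by Moitra [Mo19]. The condition was then improved to roughly $pD^7\lesssim1$ in [J+21] and $pD^5\lesssim1$ in [H+23], and to $pD^{2+o(1)}\lesssim1$ for atomic constraints over large domains in [WY24].

The strongest general result that we know of is due to Liu, Wang, Yin, Zhang and Zhou [L+26], who give deterministic and randomized algorithms when $4ep(D+1)^2\le1$. As a function of $D$ alone, this is optimal up to a constant. In terms of $c$ and $r$, it reads $p=O(c^{-2}r^{-2})$. Theorem 1.4 saves a factor of order $r/\ln r$ in general, and a factor of order $r^2$ for clauses.

For $k$-CNF formulas, the condition of [L+26] gives $d=O(2^{k/2}/k)$. Bezáková, Galanis, Goldberg, Guo and Štefankovič [B+19] proved that approximate counting is NP-hard for $d\ge5\cdot2^{k/2}$, already for monotone formulas. For monotone formulas, Hermon, Sly and Zhang [H+19] obtained a randomized algorithm for $d=O(2^{k/2})$ with a small implied constant. Corollary 1.5 shows that the threshold has order $2^{k/2}$ for all formulas.

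Similarly, for proper $q$-colorings of a $k$-uniform hypergraph we have $p=q^{1-k}$ and $s=3$. Hence Theorem 1.4 applies up to maximum degree $q^{(k-1)/2}/550$, as long as that bound is at least $k^3$.

**(1.8) Combinatorics: edge-coloring models and tensor networks.** Suppose that the coordinates are indexed by the edges of a graph of maximum degree $r$ and the constraints by its vertices. Then $c=2$, and $Z$ is a Holant sum, cf. [Re18], [Ba24]. Theorem 1.4 applies for $p\le1/(400r)$, which is the condition of the local lemma itself, up to a constant. More generally, for bounded $c$, counting is possible within a logarithmic factor of that condition. Thus the quadratic dependence on $D$ is caused by coordinates of large degree.

**(1.9) The method.** We bound ratios of partition functions by induction, as in the usual proofs of the local lemma, see [SS05]. Two other ingredients have precedents. Singling out constraints whose conditional probability has become large goes back to Beck [Be91]. Either deleting a constraint or conditioning on its violation is the basic step of [WY24] and [L+26].

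The new ingredient is a potential in which a constraint never weighs more than $O(1/c)$, even when it is certain to be violated. Hölder's inequality then controls the potential however the constraints overlap. In addition, we fix every coordinate that carries much potential before conditioning on a rare event. This is what removes the last logarithm for $k$-CNF formulas.

## 2. Proof of Theorems 1.1 and 1.2

We need the following inequality of Finner [Fi92].

**(2.1) Lemma.** *Let $F_1,\dots,F_N$ be non-negative functions on a product of probability spaces, such that at most $c$ of them depend on any given coordinate. Then*
$$\mathbf E\prod_iF_i^{1/c}\le\prod_i(\mathbf E F_i)^{1/c}.$$

*Proof.* Integrate out the coordinates one at a time. At each step apply Hölder's inequality to the at most $c$ functions involved. ∎

**(2.2) Parameters.** For Theorem 1.1, put $L=\ln r$ and $s=r$. For Theorem 1.2, put $L=1$; we may assume that $s\le r$. In both cases $r\le cs$. Increasing $p$, we assume that $p=(10^5c^2sL)^{-1}$. Let
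$$t=\lfloor50L\rfloor,\qquad\kappa=\frac1{ct},\qquad\tau=\frac\kappa{15},\qquad\xi=\begin{cases}\max\{1,\tfrac13\log_4c\}&\text{if }c\ge r^3,\\1&\text{otherwise.}\end{cases}$$
Then
$$p\,c\,t\,(r+cs)\le10^{-3},\qquad|\psi_i|\le2^\kappa,\qquad e^{-t\xi}\le p.\tag{2.2.1}$$
The first two inequalities are immediate. For the third, note that $\ln(1/p)\le12+2\ln(cr)$. If $c<r^3$, this is at most $26\ln r\le t$. If $c\ge r^3$, it is at most $12+\frac83\ln c\le24\xi\le t\xi$.

For a constraint $i$ and a pinning $\sigma$ on a set $U$, define
$$a_i(\sigma)=\min\Big\{1,\frac{p_i(\sigma)}\tau\Big\},\qquad y_i(\sigma)=\Big(1+\frac{|J_i\setminus U|}r\Big)a_i(\sigma)+\min\Big\{\frac{s_i(\sigma)}s,\frac{p_i(\sigma)}\tau\Big\}.$$
Thus $a_i\le y_i\le3a_i\le3$.

**(2.3) Lemma.** *If $j\in J_i\setminus U$, then*
$$\mathbf E_j\,y_i(\sigma,x_j)\le y_i(\sigma)-\frac{a_i(\sigma)}r .$$
*If in addition $p_i(\sigma)\ge\tau$, then $\mathbf E_j\,y_i(\sigma,x_j)\le y_i(\sigma)-1/s$. In particular, $\mathbf E_K\,y_i(\sigma,x_K)\le y_i(\sigma)$ for every $K$ disjoint from $U$.*

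*Proof.* We have $\mathbf E_j\,p_i(\sigma,x_j)=p_i(\sigma)$ and $\mathbf E_j\,s_i(\sigma,x_j)\le s_i(\sigma)$. Since the minimum is concave, neither $a_i$ nor the second term of $y_i$ increases in expectation. The coefficient of $a_i$ decreases by $1/r$, which gives the first claim.

If $p_i(\sigma)\ge\tau$, the second term of $y_i(\sigma)$ equals $s_i(\sigma)/s$, and $\mathbf E_j\,s_i(\sigma,x_j)\le s_i(\sigma)-1$. This gives the second claim. Fixing a coordinate outside $J_i$ does not change $y_i$, so the last claim follows by iteration. ∎

**(2.4) States and the potential.** A *state* is a pair $(I,\sigma)$, where $I\subset\{1,\dots,m\}$ and $\sigma$ is a pinning on a set $U$. Let
$$I_\sigma=\{i\in I:\ J_i\cap U=\emptyset\},\qquad T=I\setminus I_\sigma .$$
For $i\in I_\sigma$ we have $p_i(\sigma)\le p$, and hence $a_i(\sigma)\le p/\tau$. The *potential* of the state is
$$V(I,\sigma)=\prod_{i\in T}e^{30p}\big(1+y_i(\sigma)\big)^\kappa .$$
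We call a coordinate $j\notin U$ *heavy* if
$$p_i(\sigma)\ge\tau\ \text{ for some } i\in T\text{ with } j\in J_i,\qquad\text{or}\qquad\sum_{i\in T:\ j\in J_i}a_i(\sigma)\ge r.$$
A state with $T\ne\emptyset$ is of

- *type A* if $J_l\subset U$ and $p_l(\sigma)=1$ for some $l\in T$;
- *type B* if it is not of type A and has a heavy coordinate;
- *type C* otherwise.

In a state of type C, we have $p_l(\sigma)<\tau$ for all $l\in T$.

**(2.5) Lemma.** *Let $(I,\sigma)$ be a state.*

1. *If $l\in T$ and $p_l(\sigma)=1$, then $V(I,\sigma)\ge2^\kappa\,V(I\setminus l,\sigma)$.*
2. *If $l\in T$ and $p_l(\sigma)<\tau$, then $V(I,\sigma)\ge e^{30p+10p_l(\sigma)}\,V(I\setminus l,\sigma)$.*
3. *If $j$ is heavy, then $e^{40cp}\,\mathbf E_j\,V\big(I,(\sigma,x_j)\big)\le V(I,\sigma)$.*
4. *If no coordinate is heavy, $l\in I$ and $K=J_l\setminus U$, then*
$$e^{40crp}\,\mathbf E_K\Big([B_l]\,V\big(I\setminus l,(\sigma,x_K)\big)\Big)\le\big(3p_l(\sigma)+9p\big)\,V(I\setminus l,\sigma).$$

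*Proof.* We have $1+y_l\ge1+a_l\ge2^{a_l}$. In Part (1), $a_l=1$. In Part (2), $\kappa a_l=15p_l(\sigma)$, and $15\ln2>10$. This proves both parts.

For Part (3), only the at most $c$ constraints with $j\in J_i$ are affected by fixing $x_j$. Since $c\kappa\le1$, Hölder's inequality lets us replace each $y_i(\sigma,x_j)$ by its expectation. A constraint from $I_\sigma$ then contributes a new factor of at most
$$e^{30p}(1+3p/\tau)^\kappa\le e^{75p}.$$
For $i\in T$, let $d_i=y_i(\sigma)-\mathbf E_j\,y_i(\sigma,x_j)\ge0$. Since $1+y_i\le4$, the factor of $i$ is multiplied by at most $e^{-\kappa d_i/4}$. By Lemma 2.3, either of the two conditions defining a heavy coordinate gives $\sum_id_i\ge1/s$. Hence
$$\mathbf E_j\,V\big(I,(\sigma,x_j)\big)\le V(I,\sigma)\exp\Big\{75cp-\frac\kappa{4s}\Big\}.$$
By (2.2.1) we have $\kappa/(4s)\ge250cp$, and Part (3) follows.

For Part (4), let $N$ be the set of $i\in I\setminus l$ with $J_i\cap K\ne\emptyset$, so $|N|\le cr$. Write $y_i'=y_i(\sigma,x_K)$ and
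$$R=\prod_{i\in N}(1+y_i')^{1/c}\prod_{i\in N\cap T}\big(1+y_i(\sigma)\big)^{-1/c}.$$
Then
$$V\big(I\setminus l,(\sigma,x_K)\big)\le e^{30crp}\,R^{1/t}\,V(I\setminus l,\sigma).\tag{2.5.1}$$
We claim that
$$\mathbf E_K\,R^\xi\le3.\tag{2.5.2}$$

Suppose first that $\xi=1$. By Lemmas 2.1 and 2.3 and by (2.2.1),
$$\mathbf E_K\,R\le\prod_{i\in N\setminus T}\big(1+y_i(\sigma)\big)^{1/c}\le e^{3rp/\tau}=e^{45crpt}<3.$$

Suppose now that $\xi>1$, so that $4^\xi=c^{1/3}\ge r$. By convexity, $(1+y)^\xi\le1+4^\xi y/3$ for $0\le y\le3$. Also, $\mathbf E_K\,y_i'\le3a_i(\sigma)$. We drop the second product in $R$ and apply Lemma 2.1 to obtain
$$\mathbf E_K\,R^\xi\le\prod_{i\in N}\big(1+4^\xi a_i(\sigma)\big)^{1/c}\le\exp\Big\{c^{-2/3}\sum_{i\in N}a_i(\sigma)\Big\}.$$
Since no coordinate of $K$ is heavy, the indices in $N\cap T$ contribute at most $r^2\le c^{2/3}$ to the sum. The other indices contribute at most $crp/\tau=15c^2rpt\le0.015\,r$. Hence the exponent does not exceed $1.015$, which proves (2.5.2).

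If $R\le e^t$, then $R^{1/t}\le e$. If $R>e^t$, then, since $1/t\le\xi$, we have $R^{1/t}\le e^{1-t\xi}R^\xi\le ep\,R^\xi$. Therefore
$$\mathbf E_K\big([B_l]\,R^{1/t}\big)\le e\,p_l(\sigma)+3ep .$$
Part (4) follows from this, from (2.5.1), and from $e\cdot e^{70crp}\le e^{1.07}<3$. ∎

**(2.6) Proof of Theorems 1.1 and 1.2.** Let $Z(I)=\mathbf E\prod_{i\in I}\psi_i$, and let $Z(I,\sigma)$ be the same expectation under the pinning $\sigma$. We prove the following by induction on $|I|$.

**(2.6.1)** *Statement.*

(a) $Z(I)\ne0$, and $|Z(I)-Z(I\setminus l)|\le36p\,|Z(I\setminus l)|$ for all $l\in I$.

(b) $|Z(I,\sigma)|\le V(I,\sigma)\,|Z(I_\sigma)|$ for all pinnings $\sigma$.

Both theorems follow from (a). The case $I=\emptyset$ is trivial.

We begin with an observation. Fixing the coordinates of a set $K$ removes at most $c|K|$ constraints from $I_\sigma$. Also, $(1-36p)^{-1}\le e^{40p}$. Hence, if (a) holds for all subsets of $I_\sigma$, then
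$$\big|Z\big(I_{(\sigma,x_K)}\big)\big|\le e^{40cp|K|}\,|Z(I_\sigma)|.\tag{2.6.2}$$

Assume the statement for all sets smaller than $I$. Let $(I,\sigma)$ be a state with no heavy coordinates, let $l\in I$, and let $K=J_l\setminus U$. We have
$$Z(I,\sigma)-Z(I\setminus l,\sigma)=\mathbf E_K\Big((\psi_l-1)\,Z\big(I\setminus l,(\sigma,x_K)\big)\Big)$$
and $|\psi_l-1|\le3[B_l]$. Applying (b) and (2.6.2) to $I\setminus l$, and then Part (4) of Lemma 2.5, we obtain
$$|Z(I,\sigma)-Z(I\setminus l,\sigma)|\le\big(9p_l(\sigma)+27p\big)\,V(I\setminus l,\sigma)\,\big|Z\big((I\setminus l)_\sigma\big)\big|.\tag{2.6.3}$$
For the empty pinning, no coordinate is heavy and $V=1$. In that case (2.6.3) gives (a) for $I$.

We prove (b) for $I$ by downward induction on $|U|$. If $T=\emptyset$, then $Z(I,\sigma)=Z(I_\sigma)$ and there is nothing to prove. Otherwise, note that $(I\setminus l)_\sigma=I_\sigma$ for $l\in T$, and consider the type of the state.

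*Type A.* For $l$ as in the definition, $\psi_l$ is constant under $\sigma$. Hence $|Z(I,\sigma)|\le2^\kappa|Z(I\setminus l,\sigma)|$. We conclude by (b) for $I\setminus l$ and Part (1) of Lemma 2.5.

*Type B.* Let $j$ be heavy. We have $Z(I,\sigma)=\mathbf E_j\,Z(I,(\sigma,x_j))$. By the inner induction hypothesis, (2.6.2) and Part (3) of Lemma 2.5,
$$|Z(I,\sigma)|\le e^{40cp}\,|Z(I_\sigma)|\ \mathbf E_j\,V\big(I,(\sigma,x_j)\big)\le V(I,\sigma)\,|Z(I_\sigma)|.$$

*Type C.* Choose any $l\in T$. By (b) for $I\setminus l$, (2.6.3) and Part (2) of Lemma 2.5,
$$|Z(I,\sigma)|\le\big(1+9p_l(\sigma)+27p\big)\,V(I\setminus l,\sigma)\,|Z(I_\sigma)|\le V(I,\sigma)\,|Z(I_\sigma)|.$$

This completes the induction. ∎

## 3. Proof of Theorem 1.3

Let $\theta=1/(6\sqrt r)$. By the Efron–Stein inequality, $\|\psi_i-1\|\le\theta\sqrt r=1/6$. Define $Z(I)$ as before.

Call a set $J$ of coordinates *exposed* for $I$ if each $j\in J$ lies in at most one $J_i$ with $i\in I$. Let $F_{I,J}$ be the product $\prod_{i\in I}\psi_i$ integrated over the coordinates outside $J$. We prove the following by induction on $|I|$.

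**(3.1)** *Statement.* We have $Z(I)\ne0$ and $|Z(I\setminus l)|\le2|Z(I)|$ for all $l\in I$. Moreover, $\|F_{I,J}\|\le e^{|J|/r}|Z(I)|$ for every $J$ exposed for $I$.

The case $I=\emptyset$ is clear. For $l\in I$, the set $J_l$ is exposed for $I\setminus l$. Hence
$$|Z(I)-Z(I\setminus l)|=\big|\mathbf E\,(\psi_l-1)F_{I\setminus l,J_l}\big|\le\frac e6\,|Z(I\setminus l)|,$$
and the first two claims follow.

We prove the third claim by induction on $|J|$, starting from $F_{I,\emptyset}=Z(I)$. Pick $j\in J$. If $j$ lies in no $J_l$ with $l\in I$, then $F_{I,J}=F_{I,J\setminus j}$. Otherwise $j\in J_l$ for a unique $l\in I$.

The symmetric difference $J'$ of $J$ and $J_l$ is exposed for $I\setminus l$. No $\psi_i$ with $i\in I\setminus l$ depends on the coordinates in $J\cap J_l$. Therefore
$$F_{I,J}-F_{I,J\setminus j}=\mathbf E_{J_l\setminus J}\Big((\psi_l-\mathbf E_j\psi_l)\,F_{I\setminus l,J'}\Big).$$
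By the Cauchy–Schwarz inequality, the squared modulus of the right hand side is at most
$$\mathbf E_{J_l\setminus J}|\psi_l-\mathbf E_j\psi_l|^2\cdot\mathbf E_{J_l\setminus J}|F_{I\setminus l,J'}|^2 .$$
These two factors depend on the disjoint sets $J\cap J_l$ and $J\setminus J_l$, so they are independent. Hence
$$\|F_{I,J}-F_{I,J\setminus j}\|\le\theta\,\|F_{I\setminus l,J'}\|\le2e\theta\,e^{|J|/r}|Z(I)|.$$
The difference on the left is orthogonal to $F_{I,J\setminus j}=\mathbf E_jF_{I,J}$. Thus
$$\|F_{I,J}\|^2\le\big(e^{-2/r}+4e^2\theta^2\big)\,e^{2|J|/r}|Z(I)|^2 .$$
Since $e^{-2/r}\le1-1/r$ and $4e^2\theta^2<1/r$, the claim follows. ∎

## 4. Optimality

**(4.1) Dependence on $c$ and $r$.** For all $r\ge2$ and $c\ge9$, we construct a system with $p=O(c^{-2}r^{-1})$ and weights $|\psi_i|\le1$ such that $Z=0$. The construction simulates the classical zeros of the independence polynomial of a tree, see [SS05].

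Let $g=\lfloor(c-1)/2\rfloor\ge4$ and $\Delta=g(r-1)$. Take a complete $\Delta$-ary rooted tree of depth $h$, and split the children of each vertex into $g$ groups of size $r-1$. To each vertex $v$ assign a coordinate $x_v\in\{0,1\}$ with $\mathbf P(1)/\mathbf P(0)=\alpha$. There are two kinds of constraints.

- For each vertex $v$ and each group of its children, take the event that $x_v=1$ and $x_w=1$ for some $w$ in the group. Its weight is 0.
- For each vertex $v$, introduce $g$ new coordinates $z\in\{0,1\}$ with $\mathbf P(1)/\mathbf P(0)=\beta=\tan(\pi/g)\le4/g$. For each of them take the event $x_v=z=1$. Its weight is the imaginary unit $\mathbf i$.

Each coordinate is involved in at most $2g+1\le c$ events. Each event has probability at most $\max\{(r-1)\alpha^2,\alpha\beta\}$.

Integrating out the coordinates $z$ multiplies the weight of $x_v=1$ by
$$\Big(\frac{1+\mathbf i\beta}{1+\beta}\Big)^g=-\eta,\qquad\text{where }\ \eta\ge e^{-4}.$$
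Hence $Z$ is a positive multiple of $Z_h=\sum_S(-\lambda)^{|S|}$, where $\lambda=\eta\alpha$ and $S$ ranges over the independent sets of the tree. With $Z_{-1}=1$, we have
$$Z_h=Z_{h-1}^\Delta(1-R_h),\qquad R_0=\lambda,\qquad R_{h+1}=\lambda(1-R_h)^{-\Delta},$$
as long as the earlier values of $R$ are less than 1.

For $\lambda=1/\Delta$ and $R_h<1$, we have $R_{h+1}\ge R_h+1/\Delta$. So there is a first $h$ with $R_h\ge1$. For this $h$, the values $R_0,\dots,R_{h-1}$ stay below 1 for all $0\le\lambda\le1/\Delta$, by monotonicity. Thus $R_h$ is continuous on this interval, and it vanishes at $\lambda=0$. Hence $R_h=1$ for some $0<\lambda\le1/\Delta$. For this $\lambda$ we have $Z=0$ and $\alpha\le e^4/\Delta$, so that
$$p\le\frac{e^8}{g^2(r-1)}=O\Big(\frac1{c^2r}\Big).$$

**(4.2) Computational complexity.** The hard instances of [B+19] are monotone formulas with clauses of $2\lceil k/2\rceil$ variables. For them, approximate counting is NP-hard when $d\ge5\cdot2^{k/2}$. Hence, unless NP = RP, the bound in Corollary 1.5 can be improved by at most an absolute constant factor.

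**(4.3) Questions.** We do not know whether the factor $\ln r$ in Theorem 1.1 is needed for $3\le c<r^3$. The example in Section 4.1 is an obstruction to zero-freeness only, and it would be interesting to know whether counting remains tractable for $p$ of order $1/(c^2+cr)$. Our algorithms count the solutions but do not sample them.

## 5. Approximations

**(5.1) The deterministic algorithm.** We use the interpolation method [Ba16], with coefficients computed as in [PR17]. For a set $S$ of constraints, let
$$P_S(u)=\mathbf E\prod_{i\in S}\big(1+(u-1)[B_i]\big),$$
and let $P$ be this polynomial for the set of all constraints. Then $P(1)=1$, and we want to approximate $P(0)$.

In each case of Part (1) of Theorem 1.4, we have $P(u)\ne0$ for $|u|\le\rho$, where $\rho>1$ depends only on $c$ and $r$. In the first two cases this follows from Theorems 1.1 and 1.2. In the third case, take $\rho=2$ and apply Theorem 1.3 to
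$$\psi_i=\frac{1+(u-1)[B_i]}{1+(u-1)\mathbf P(B_i)}.$$
For these functions, $\|\psi_i-\mathbf E_j\psi_i\|\le3\sqrt p/(1-3p)\le1/(6\sqrt r)$.

The function $\varphi(z)=(1-\rho z)/(1-z/\rho)$ maps the unit disc onto the disc $|u|<\rho$, with $\varphi(0)=1$ and $\varphi(1/\rho)=0$. Hence $f(z)=\ln P(\varphi(z))$ is holomorphic for $|z|<1$, with $f(0)=0$ and $\operatorname{Re}f\le m\ln\rho$. By Carathéodory's inequality, its Taylor coefficients have modulus at most $2m\ln\rho$. So the Taylor polynomial of degree $N$ approximates $f(1/\rho)=\ln P(0)$ within $2m\rho^{-N}$. It suffices to take $N=O_\rho(\ln(2m/\epsilon))$.

This Taylor polynomial is determined by the first $N$ Taylor coefficients of $\ln P$ at $u=1$. By inclusion–exclusion,
$$\ln P=\sum_S\omega_S,\qquad\omega_S=\sum_{S'\subset S}(-1)^{|S\setminus S'|}\ln P_{S'}.$$
Call two constraints adjacent if they share a coordinate. If $S$ is disconnected, then $\omega_S=0$, by independence. Also, $\omega_S=O\big((u-1)^{|S|}\big)$. Indeed, if each constraint is given its own variable $u_i$, then $\omega_S$ vanishes whenever $u_i=1$ for some $i\in S$.

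Thus only connected sets with $|S|\le N$ matter. There are at most $mN(ecr)^N$ of them, and they can be listed in comparable time. For each, $\omega_S$ is computed to order $N$ by enumeration in $(2q^r)^{O(N)}$ operations. This proves Part (1) of Theorem 1.4. ∎

**(5.2) The randomized algorithm.** We turn the induction of Section 2.6 into an unbiased estimator. Let $\psi_i=1-[B_i]$, and put
$$Q(I,l)=\frac{Z(I\setminus l)}{Z(I)},\qquad W(I,\sigma)=\frac{Z(I,\sigma)}{Z(I_\sigma)},\qquad Y(I,\sigma,x_K)=\frac{Z(I,(\sigma,x_K))}{Z(I_\sigma)}.$$
By telescoping, $Y$ is the product of $W(I,(\sigma,x_K))$ and at most $c|K|$ numbers $Q(I',\cdot)$ with $I'\subset I_\sigma$. We estimate $Y$ by the product of independent estimates of these factors.

We estimate $W(I,\sigma)$ as follows.

- If $T=\emptyset$, return 1. In a state of type A, return 0.
- In a state of type B, choose a heavy $j$, draw $x_j$, and return an estimate of $Y(I,\sigma,x_j)$.
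- In a state of type C, choose $l\in T$, and put $b=p_l(\sigma)$ and $K=J_l\setminus U$. With probability $1/(1+b)$, return $1+b$ times an estimate of $W(I\setminus l,\sigma)$. Otherwise, draw $x_K$ conditioned on $\sigma$ and $B_l$, and return $-(1+b)$ times an estimate of $Y(I\setminus l,\sigma,x_K)$.

To estimate $Q(I,l)$, put $b=\mathbf P(B_l)$ and draw an integer $g\ge0$ with probability $(1-b)b^g$. Draw $g$ independent points $x_{J_l}$ conditioned on $B_l$. Return $(1-b)^{-1}$ times the product of independent estimates of $Y(I\setminus l,\emptyset,x_{J_l})$ at these points. This rule reflects the identity
$$Q(I,l)=\sum_{g\ge0}\Big(\mathbf E\,[B_l]\,Y(I\setminus l,\emptyset,x_{J_l})\Big)^g .$$
The oracle suffices to recognize the type of a state, and to draw the conditioned points one coordinate at a time.

For a run of the procedure, let $M$ be the number of calls of type B, of type C and to $Q$. Let $H$ be $e^{pM}$ times the product of the squares of all the multipliers $1+b$ and $(1-b)^{-1}$ used in the run. Then $H\ge e^{pM}$, and the square of the output is at most $H$. We claim that
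$$\mathbf E\,H\le V(I,\sigma)\ \text{ for } W(I,\sigma),\qquad\mathbf E\,H\le e^{15p}\ \text{ for } Q(I,l).\tag{5.2.1}$$

We use the same order of induction as in Section 2.6. Calls that return at once have $H=1\le V$. In a state of type B, Part (3) of Lemma 2.5 gives
$$\mathbf E\,H\le e^{p+15cp}\,\mathbf E_j\,V\big(I,(\sigma,x_j)\big)\le V(I,\sigma).$$
In a state of type C, Parts (4) and (2) give
$$\mathbf E\,H\le e^p(1+b)(1+3b+9p)\,V(I\setminus l,\sigma)\le V(I,\sigma).$$
For $Q$, Part (4) with the empty pinning gives
$$\mathbf E\,H\le\frac{e^p}{1-b}\sum_{g\ge0}(12p)^g\le e^{15p}.$$
This proves (5.2.1). In particular, all the estimates are integrable, and the same induction shows that they are unbiased.

It follows that the estimate of $Q\ge1$ has variance at most $e^{15p}-1\le1$. By Jensen's inequality, $\mathbf E\,M\le15$. Each counted call makes on average at most one direct call to $W$, so the expected total number of calls is $O(1)$.

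Finally,
$$\frac1Z=\prod_{l=1}^mQ(\{1,\dots,l\},l).$$
We estimate each factor by the average of $\lceil32m/\epsilon^2\rceil$ independent runs. The product of the averages is unbiased, and its relative variance is at most $\epsilon^2/16$. By Chebyshev's inequality, it is within a factor $1\pm\epsilon/2$ of $1/Z$ with probability at least $3/4$. The expected number of calls is $O(m^2/\epsilon^2)$, and each takes polynomial time. This proves Part (2) of Theorem 1.4. ∎

**(5.3) Proof of Corollary 1.5.** Let $X=\{0,1\}^n$ with the uniform measure, and let $B_i$ be the event that the $i$-th clause is false. Take
$$p=2^{-k},\qquad r=2k,\qquad s=2,\qquad c=\lfloor2^{k/2}/450\rfloor .$$
For $k\ge60$ we have $c\ge r^3$, and $10^5c^2sp<1$. Thus the parameters are as in Theorem 1.2. Each $p_i(\sigma)$ is either 0 or $2^{-|J_i\setminus U|}$, so the oracle is available. The corollary follows from Theorem 1.4. ∎
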